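# The Threshold for Coloring Random Graphs by Local Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Message passing algorithms such as Belief Propagation are popular heuristics for coloring the sparse random graph $G(n,d/n)$ with $k$ colors. Their reach is often linked to the clustering and freezing transitions, which both occur at $d=k(\ln k+\ln\ln k+O(1))$. We show that the threshold for message passing with a bounded number of rounds is
$$d=k\big(\ln k+(2+o_k(1))\ln\ln k\big),$$
strictly beyond both transitions. Below this threshold we give a linear time algorithm that finds a proper $k$-coloring. Above it, every local algorithm leaves a linear number of vertices uncolored. Both statements follow from a result on the $d$-regular tree: the largest density of an independent set that is a factor of i.i.d. labels is $(\ln d+(1+o_d(1))\ln\ln d)/d$.

## 1 Introduction and Results

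### 1.1 Message Passing Algorithms

For which average degrees $d$ can a message passing algorithm find a $k$-coloring of $G(n,d/n)$? This question motivates the work of Coja-Oghlan, Mossel and Vilenchik [11]. They proved that Belief Propagation (BP) recovers the unique 3-coloring of certain regular expanders. They also pointed out that no rigorous analysis explains the success of BP and Survey Propagation (SP) on $G(n,d/n)$, where the colorings are exponentially many.

For large $k$, colorings exist up to $d=(2k-1)\ln k-O(1)$ [12], while the known efficient algorithms stop near $d=k\ln k$ [2, 17]. The usual explanation is that the set of colorings breaks into clusters at about this degree [1, 20], and that soon afterwards most vertices of a typical coloring become frozen [23, 29]. Both transitions are known to within $O(k)$. The reconstruction threshold, which marks the onset of clustering in the cavity method, and the freezing threshold are both of the form
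$$d=k(\ln k+\ln\ln k+O(1)),\tag{1.1}$$
see [23, 26]. Repeatedly removing greedy independent sets also reaches a degree of this form. It is therefore tempting to regard (1.1) as the limit for message passing. We show that it is not, and we locate the true limit.

### 1.2 The Threshold for Local Algorithms

In a *local algorithm* every vertex receives an independent uniform label from $[0,1]$. The output at $v$ is a measurable function of the isomorphism type of the labelled radius $r$ neighborhood of $v$. The radius is arbitrary but does not depend on $n$. A local coloring algorithm gives each vertex one of $k$ colors or leaves it blank, and never gives adjacent vertices the same color. Every message passing scheme that runs for a bounded number of rounds is local, whatever its update and decimation rules.

**Theorem 1.** *There are constants $C,k_0$ such that the following holds for all fixed $k\ge k_0$ and $d>0$.*

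1. *If $d\le k(\ln k+2\ln\ln k-C)$, then a randomized algorithm finds a proper $k$-coloring of $G(n,d/n)$ in time $O(n)$ with high probability. Moreover, for each $\eta>0$ some local algorithm leaves at most $\eta n+o(n)$ vertices blank in expectation.*
2. *If $d\ge k\big(\ln k+2\ln\ln k+C\sqrt{\ln\ln k\cdot\ln\ln\ln k}\,\big)$, then every local algorithm leaves at least $n/\ln k-o(n)$ vertices blank in expectation.*

Let $\mathbb T_d$ be the infinite $d$-regular tree. The *density* of a locally defined set is the probability that it contains a given vertex. Let $\alpha_d$ be the supremum of the densities of the independent sets that local algorithms produce on $\mathbb T_d$. By a standard approximation, the supremum over all factors of i.i.d. is the same.

**Theorem 2.** *There is a constant $C$ such that for all large $d$,*
$$\ln d+\ln\ln d-4\ \le\ d\,\alpha_d\ \le\ \ln d+\ln\ln d+C\sqrt{\ln\ln d\cdot\ln\ln\ln d}.$$

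The reconstruction threshold of the hard-core model lies at density $(\ln d+(1+o(1))\ln\ln d)/d$ [6]. Thus, to second order, the local threshold agrees with the reconstruction threshold for independent sets and exceeds it for colorings.

**Corollary 3.** *For every large $d$ there is $g$ such that all graphs of maximum degree at most $d$ and girth at least $g$ have fractional chromatic number at most $d/(\ln d+\ln\ln d-4)$.*

### 1.3 Related Work

Greedy coloring of random graphs goes back to Grimmett and McDiarmid [17]. Achlioptas and Molloy [2] analyzed a list coloring algorithm that works up to $d\sim k\ln k$. Galanis and Zhang [14] recently obtained sampling algorithms up to the same leading order. For triangle-free graphs, Shearer [25] found independent sets of density $(\ln d-O(1))/d$, and the greedy algorithm on graphs of large girth gives $(\ln d+o(1))/d$ [21]. To the best of our knowledge, no earlier algorithm improves the numerator by an unbounded amount in the sparse setting, or provably colors beyond the freezing threshold for large $k$. For dense graphs, Krivelevich and Sudakov [19] gained a second order term by exhaustive search on a small remainder. Physicists have argued that atypical solutions may stay accessible after typical ones freeze [8], and have studied how far reweighting can delay clustering [9].

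Gamarnik and Sudan [15] showed that local algorithms cannot find nearly maximum independent sets. Rahman and Virág [24] then proved $d\alpha_d=(1+o(1))\ln d$, also for $G(n,d/n)$, and Wein [28] extended the bound to low degree polynomials. These results leave the second order term open.

Our upper bound uses their idea of running an algorithm on partly resampled randomness, with a branching pattern as in Huang and Sellke [18]. Our entropy inequality is a conditional form of the edge–vertex inequality for factors of i.i.d. [4, 7]. We derive it from the concavity of the Bethe entropy on trees [27]. Our algorithm combines the swaps of local search [3] with a peeling process like the erasure decoder of [22].

## 2 The Exchange Algorithm

Throughout, $L=\ln d$ and $\ell=\ln\ln d$. The *mass* of a set is $d$ times its density.

Suppose that the current independent set has mass $L+y$. Then the vertices with no neighbor in it have mass about $e^{-y}$, which is why the greedy algorithm stalls at $y=O(1)$. However, the vertices with exactly *one* neighbor in it have mass about $Le^{-y}$, and each of them can be swapped for that neighbor. One swap creates about $Le^{-y}$ new opportunities to swap, and about $e^{-y}$ vertices that can be added for free. So the swaps sustain themselves while $y<\ell-O(1)$. Swaps of total mass $\Theta(L)$ suffice to get there.

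Set $\varepsilon=L^{-3}$ and $R=\lfloor L/(10\varepsilon)\rfloor$. The numbers $\gamma_1,\dots,\gamma_R\in[0,1]$ depend only on $d$ and are specified in Section 3.3.

> **Algorithm** `Exchange`
>
> 1. Each vertex $v$ draws a uniform $U_v\in[0,1]$. Independently it becomes a *holder*, a *swapper* or a *filler*, each with probability $1/3$.
> 2. Go through the holders in increasing order of $U_v$, and add a holder to $S$ if it has no neighbor in $S$. Let $T=\emptyset$.
> 3. In round $0$, each vertex of $S$ leaves $S$ independently with probability $\varepsilon/L$.
> 4. In rounds $i=1,\dots,R$, call a vertex *active* if it has no neighbor in $T$ and has a neighbor that left $S$ in round $i-1$. Do the following simultaneously.
>    - Each active filler with no neighbor in $S$ joins $T$.
>    - Each active swapper $v$ with $U_v\le\gamma_i$ and exactly one neighbor in $S$ joins $T$, and that neighbor leaves $S$.
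> 5. Delete the endpoints of all edges inside $T$, and output $S\cup T$.

The output is an independent set. To color a graph, we extract such sets repeatedly (Section 4).

**Remark 4.** Step 2 only looks along paths on which $U_v$ decreases. Hence the output at a vertex of $\mathbb T_d$ is almost surely determined by a finite neighborhood. Discard the vertices for which radius $r$ does not suffice. This gives a local algorithm, and the loss in density tends to $0$ as $r\to\infty$.

**Remark 5.** One can also decimate one vertex at a time, in random order, guided by BP or SP messages of bounded depth. Such algorithms can be approximated by local ones in the same way, cf. [16]. The second part of Theorem 1 is uniform in the radius, so it applies to them as well.

## 3 Proof of Theorem 2

### 3.1 Preliminaries and Notation

Asymptotic notation in this section refers to $d\to\infty$ and is uniform in the radius. Fix adjacent vertices $o,o'$ of $\mathbb T_d$. A *field* is a family $x=(x_v)$ of numbers in $[0,1]$ computed by a local algorithm. Its mass is $\langle x\rangle=d\,\mathbb E x_o$. We identify sets with their indicators.

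Let $h$ be the binary entropy, in nats. We often use $a\ln(1/a)\le h(a)\le a\ln(e/a)$. By Jensen's inequality, a field $x$ supported on a set $A$ satisfies
$$\langle h(x)\rangle\le\langle x\rangle\ln\big(e\langle A\rangle/\langle x\rangle\big).\tag{3.1}$$

Two mutually exclusive events of probabilities $a$ and $b$ have mutual information
$$J(a,b)=\int_0^a\!\!\int_0^b\frac{ds\,dt}{1-s-t}.$$
Call a pair $(x,y)$ of fields *admissible* if $x_o+y_{o'}\le1$. Define
$$Q(x,y)=d^2\,\mathbb E[x_oy_{o'}],\qquad \Pi(x,y)=d^2\,\mathbb E\Big[y_{o'}\ln\frac1{1-x_o}\Big],\qquad [x,y]=d^2\,\mathbb E J(x_o,y_{o'}),$$
where the last quantity requires admissibility. Then $Q$ is symmetric and $Q\le\Pi\le[\,\cdot,\cdot\,]$. Furthermore,
$$[x,y]\le\Pi(x,y)/(1-\eta)\qquad\text{if } y_{o'}\le\eta(1-x_o)\text{ always}.\tag{3.2}$$
The *Bethe entropies* are
$$\Phi(x,y)=\langle h(x)\rangle+\langle h(y)\rangle-[x,y],\qquad\Phi(x)=\tfrac12\Phi(x,x).$$

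**Lemma 6.** *Let $\mathcal G$ be the $\sigma$-algebra generated by applying one fixed measurable function to each label.*

1. *If $(x,y)$ is admissible, then $\Phi(\mathbb E[x|\mathcal G],\mathbb E[y|\mathcal G])\ge\Phi(x,y)$.*
2. *If $\sigma,\tau$ are locally computed processes with finitely many values, then*
$$d\cdot I(\sigma_o;\tau_{o'}|\mathcal G)\le H(\sigma_o|\mathcal G)+H(\tau_o|\mathcal G).$$

*In particular, $\Phi(x,y)\ge0$ if $x,y$ are the conditional probabilities given $\mathcal G$ of two local subsets of one independent set.*

*Proof.* Consider a graph with a distribution on a finite set at each vertex, and a coupling of the two endpoint distributions on each edge. Let $F$ be the sum of the vertex entropies minus the sum of the mutual informations on the edges. On a finite tree, $F$ is the entropy at the root plus the conditional entropy of each other vertex given its parent. Hence on a forest $F$ is a concave function of the distributions.

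Run the local rules on a finite $d$-regular graph whose girth is much larger than their radius, and pass to its bipartite double cover. For part 1, put Bernoulli laws with means $x_v$ and $y_v$ on the two sides, with the coupling that excludes two ones. This coupling is linear in $(x,y)$. For part 2, use the point masses at $\sigma_v$ and $\tau_v$, so that $F=0$.

Now average out the labels given $\mathcal G$, one vertex at a time. Each step changes the distributions only within a forest. By Jensen's inequality it does not decrease $\mathbb EF$. Dividing by the number of vertices gives both claims. ∎

The next lemma says that a thinly spread field cannot avoid the neighborhood of a field whose mass exceeds $L$.

**Lemma 7.** *Let $x,y$ be fields with $\langle x\rangle\le3L$, $y\le L^{-4}$ and $\mu=\langle y\rangle\le L$. Then*
$$\Pi(x,y)-\langle h(y)\rangle\ge\mu(\langle x\rangle-L)-O(1+\mu).$$

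*Proof.* Multiplying $x$ by $1-1/L$ decreases $\Pi$ and changes $\langle x\rangle$ by at most $3$. So assume $x\le1-1/L$. With $K=L^2$, the pair $(x,Ky)$ is admissible. Lemma 6 with the trivial $\sigma$-algebra gives
$$\Phi(x,Ky)\le3L^2+K\mu\ln\frac{ed}{K\mu}-K\mu\langle x\rangle.$$
On the other hand, (3.2) and the bounds on $h$ give
$$\Phi(x,Ky)\ge K\langle h(y)\rangle-K\mu(1+\ln K)-\frac{K\,\Pi(x,y)}{1-1/L}.$$
Since $\mu\ln\mu\ge-1$, it follows that
$$\frac{\Pi(x,y)}{1-1/L}\ge\langle h(y)\rangle+\mu(\langle x\rangle-L)-O(1+\mu).$$
By (3.1) the right side is $O(L(1+\mu))$ in absolute value. Multiplying by $1-1/L$ finishes the proof. ∎

### 3.2 Outline of the Analysis

The lower bound is the following statement, which we prove in Section 3.3.

**Proposition 8.** *For large $d$, some local independent set in $\mathbb T_d$ has mass at least $L+\ell-4$.*

For the upper bound, let $I$ be a local independent set of mass $\Delta\in[L,2L]$. We reveal the label of each vertex at an independent uniform time in $[0,1]$. Let $\mathcal F_t$ record the labels revealed by time $t$, together with their times. Lemma 6 applies to these $\sigma$-algebras. Put
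$$p_v(t)=\mathbb P(v\in I\mid\mathcal F_t),\qquad H(t)=\{v:\ p_v(s)>L^{-4}\text{ for some }s\le t\}.$$
The martingale $p_v$ is constant except for jumps at the times of the finitely many labels near $v$. In particular, $\langle I\cap H(t)\rangle$ increases continuously from $0$ to $\Delta$. By optional stopping, for $s\le t$,
$$\langle H(t)\setminus H(s)\rangle\le L^4\,\langle I\cap H(t)\setminus H(s)\rangle,\qquad\text{so}\quad\langle H(t)\rangle\le2L^5.\tag{3.3}$$

The first step gives the right order of the second term. It also shows that little uncertainty remains near the end of the process.

**Proposition 9.** *We have $\Delta\le L+1000\ell$. There is a time $t_0$ such that $H=H(t_0)$ satisfies*
$$\langle I\setminus H\rangle=\ell^2+O(1),\qquad\langle h(p(t_0))1_H\rangle=O(\ell^3),\qquad\langle h(p(t_0))\rangle=O(\ell^6).$$
*Moreover, if $\langle I\setminus H(t)\rangle\le\ell$, then $\langle p(t)(1-p(t))\rangle=O(\ell)$.*

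To obtain the sharp constant, set
$$\theta_i=\ell^{-10i}\quad(i=1,2,3),\qquad m=\sqrt{\ell\ln\ell}.$$
By continuity there is a time $t_1$ at which $p=p(t_1)$ satisfies $\langle p\,1\{p\le\theta_3\}\rangle=m$. Then $\langle I\setminus H(t_1)\rangle\le m$. Hence $t_1>t_0$ and
$$\langle p(1-p)\rangle=O(\ell).\tag{3.4}$$
Write $\mathbb E_0=\mathbb E[\,\cdot\,|\mathcal F_{t_0}]$ and $p_0=p(t_0)$. Let
$$\rho_i=\langle(1-p)1\{p\ge1-\theta_i\}\rangle.$$
This is the mass of the vertices that are nearly certain at time $t_1$ and yet do not end up in $I$. The next proposition says that each unit of this mass can pay about $\ell$ towards the cost in Lemma 7.

**Proposition 10.** *Let $i\in\{1,2\}$, and let $D\subset\{p\le\theta_{i+1}\}$ be a local $\mathcal F_{t_1}$-measurable set. Put*
$$K=\lceil\ell^8/\theta_i\rceil,\qquad x=\mathbb E_0[p\,1\{p>\theta_i\}],\qquad b=\mathbb E_0[p(1-p)^{K-1}1_D].$$
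*Then $\langle b\rangle=(1-O(\ell^{-2}))\langle p1_D\rangle$, and*
$$\Pi(x,b)-\langle h(b)\rangle\le\rho_i\ell+O(\ell\ln\ell).$$

Finally, two exceptional populations are small.

**Proposition 11.** *We have $\langle p\,1\{p\le\theta_2\}1_H\rangle=O(1)$ and $\langle p\,1\{\theta_3<p\le\theta_2\}\rangle=O(\ln\ell)$.*

*Proof of Theorem 2.* Proposition 8 is the lower bound. Random thinning can reduce the mass of an independent set to any smaller value, so Proposition 9 implies $d\alpha_d<2L$. Choose $I$ with $\Delta\ge d\alpha_d-1$. Then $\Delta\in[L,2L]$.

Apply Proposition 10 with $i=2$ and $D=\{p\le\theta_3\}\setminus H$. By Proposition 11,
$$\langle x\rangle=\Delta-m-O(\ln\ell),\qquad\langle b\rangle=m-O(1).$$
Since $b\le p_01_{H^c}\le L^{-4}$, Lemma 7 applies and yields
$$(m-O(1))\,(\Delta-L-m-O(\ln\ell))\le\rho_2\ell+O(\ell\ln\ell).\tag{3.5}$$

Every neighbor of a vertex with $p\ge1-\theta_2$ has $p\le\theta_2$. Therefore
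$$\{p\ge1-\theta_2\}\cup(I\cap\{p>\theta_2\})$$
is a local independent set. Its mass is $\langle x\rangle+\rho_2$, and by the choice of $I$ this is at most $\Delta+1$. Thus $\rho_2\le m+O(\ln\ell)$. Substituting in (3.5) gives
$$\Delta-L\le\ell+m+O(\ell\ln\ell/m)=\ell+O(\sqrt{\ell\ln\ell}).\qquad∎$$

### 3.3 Proof of Proposition 8

We first run `Exchange` on the rooted tree $\mathbb T'$ in which every vertex has $d-1$ children. Let $g(u)$ be the probability that the root enters $S$ in Step 2 with $U\le u$. Then $g'=\frac13(1-g)^{d-1}$ and $g(0)=0$. Hence
$$g(1)=1-\Big(\frac{d+1}3\Big)^{-1/(d-2)}=\frac{L-\ln3+o(1)}d.$$

Let $s_i/d$ and $t_i/d$ be the probabilities that the root lies in $S$ and in $T$ after round $i$. Let $r_i/d$ be the probability that it leaves $S$ in round $i$. Define recursively
$$z_i=\frac d3e^{-s_i-t_i},\qquad\gamma_{i+1}=\frac{\varepsilon}{s_iz_ir_i}.$$
We claim that, uniformly for $i\le R$,
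$$s_i\ge0.8L,\qquad r_i=(1+o(1))\varepsilon,\qquad1/z_i=(1+o(1))(1+i\varepsilon).\tag{3.6}$$
This holds for $i=0$, and it implies $\gamma_{i+1}<1$.

Assume (3.6) up to round $i$. For $N\in\{d-2,d-1,d\}$, consider $N$ independent copies of the root. The probability that none is in $S\cup T$ after round $i$, while at least one left $S$ in round $i$, is
$$\pi_i(N)=\Big(1-\frac{s_i+t_i}d\Big)^N-\Big(1-\frac{s_i+t_i+r_i}d\Big)^N=\frac{3z_ir_i}d(1+O(\varepsilon)).$$
Now let the root have $N\in\{d-1,d\}$ children. This covers both $\mathbb T'$ and $\mathbb T_d$.

*Joining $T$.* A filler or swapper has no effect on other vertices until it joins $T$. Until then its children evolve as independent copies of the root of $\mathbb T'$. It has at most one opportunity to join, because its number of neighbors in $S$ only decreases. So the root joins $T$ in round $i+1$ as a filler, respectively as a swapper, with probability
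$$\frac{\pi_i(N)}3=\frac{z_ir_i}d(1+O(\varepsilon)),\qquad\frac{\gamma_{i+1}}3\cdot\frac{Ns_i}d\,\pi_i(N-1)=\frac\varepsilon d(1+O(\varepsilon)).\tag{3.7}$$

*Leaving $S$.* Condition on the root's own random choices and on its being in $S$ after round $0$. Its subtrees are then independent. Each is conditioned on an event of probability $1-O(L/d)$, namely that the child was not selected earlier in Step 2. This event always holds for a swapper.

Say that a child *makes a request* in round $j+1$ if it is a swapper with $U\le\gamma_{j+1}$ and its own children satisfy the event defining $\pi_j(d-1)$. Before conditioning, this has probability
$$\frac{\gamma_{j+1}}3\pi_j(d-1)=\frac{\varepsilon}{s_jd}(1+O(\varepsilon)).$$
For one child, the requests in different rounds are disjoint events of total probability $O(1/d)$. The root leaves $S$ at the first request. Hence, given that it is in $S$ after round $i$, it leaves in round $i+1$ with probability
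$$(\varepsilon/s_i)(1+O(\varepsilon)).\tag{3.8}$$

From (3.7) and (3.8) we get $r_{i+1}=\varepsilon(1+O(\varepsilon))$ and
$$s_{i+1}+t_{i+1}=s_i+t_i+z_ir_i(1+O(\varepsilon))+O(\varepsilon^2).$$
Since $1/L\le z_i\le2$, this gives $1/z_{i+1}=1/z_i+r_i(1+O(\varepsilon L))$. As $R\varepsilon\le L/10$, claim (3.6) follows by induction. In particular,
$$s_R+t_R=\ln\frac d{3z_R}=L+\ell-\ln30+o(1).$$

On $\mathbb T_d$, Step 2 selects the root with probability $\int_0^1\frac13(1-g)^d=g(1)(1-O(L/d))$. Together with (3.7) and (3.8), this shows that $S\cup T$ has mass $s_R+t_R+O(\varepsilon L)$ on $\mathbb T_d$.

It remains to account for Step 5. Two adjacent vertices of $T$ must have joined in the same round, and until then neither affects the other. For a given edge and round this has probability $O(\varepsilon^2/d^2)$. So Step 5 deletes mass $O(R\varepsilon^2)=o(1)$. Since $\ln30<4$, Remark 4 completes the proof. ∎

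### 3.4 Proof of Proposition 9

Let $M=\lceil\Delta\rceil$ and $\delta=\Delta/M\in[1/2,1]$. Choose times $0=u_0<\dots<u_M=1$ such that $H_j=H(u_j)$ satisfies $\langle I\cap H_j\rangle=j\delta$. Put
$$a^j=p(u_j)1_{H_j},\qquad E_j=\Phi(a^j)+\langle h(a^j)\rangle,\qquad Y_j=j\delta+\frac{E_j}{40\ell}.$$
Then $Y_0=0$ and $Y_M=\Delta$. By Lemma 6, $E_j\ge\langle h(a^j)\rangle\ge0$.

*One step.* Fix $j<M$. Write $a^{j+1}=a+b$, where $a$ is supported on $H_j$ and $b$ on $H_{j+1}\setminus H_j$. A bar will denote conditional expectation given $\mathcal F_{u_j}$. Then $\bar a=a^j$ and $\bar b\le L^{-4}$. By (3.1) and (3.3),
$$\langle h(b)\rangle\le\delta(4\ell+1).$$
Let $G=\langle h(\bar a)\rangle-\langle h(a)\rangle\ge0$. The supports of $a$ and $b$ are disjoint, and $\Phi(a)\le\Phi(\bar a)$ by Lemma 6. Therefore
$$E_j-E_{j+1}\ge G+[a,b]-2\delta(4\ell+1).\tag{3.9}$$

To bound $G+[a,b]$ from below, define
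$$f(s)=(1-1/L)\big(s+\tfrac12s(1-s)\big),\qquad x=f(a),\qquad y=b/4.$$
We have $1-f(s)\ge\max\{(1-s)/2,(1-s)^2\}$. Hence $y_{o'}\le(1-x_o)/2$, and (3.2) gives
$$[x,y]\le2\Pi(x,y)\le\Pi(a,b)\le[a,b].$$

Next, the binary relative entropy is $\mathrm{KL}(s\|s')=\int_{s'}^s\frac{s-w}{w(1-w)}\,dw$. Since $0<f'\le\frac32(1-1/L)$ and $f(w)(1-f(w))\ge\frac12(1-1/L)w(1-w)$, a change of variables gives
$$\mathrm{KL}(f(s)\|f(s'))\le5\,\mathrm{KL}(s\|s').$$
The conditional mean minimizes the expected relative entropy, so
$$\langle h(\bar x)\rangle-\langle h(x)\rangle=\langle\mathrm{KL}(x\|\bar x)\rangle\le\langle\mathrm{KL}(f(a)\|f(\bar a))\rangle\le5G.$$

Lemma 7 and the inequality $\Phi(\bar x,\bar y)\ge\Phi(x,y)$ now yield
$$\tfrac\delta4(\langle x\rangle-L)-O(1)\le\Pi(\bar x,\bar y)-\langle h(\bar y)\rangle\le5G+[a,b].$$
Set $\varphi_j=\langle a(1-a)\rangle$. Then $\langle x\rangle\ge j\delta+\varphi_j/2-3$, and (3.9) becomes
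$$E_j-E_{j+1}\ge\tfrac\delta{20}\big(j\delta+\varphi_j/2-L\big)-8\delta\ell-O(1).\tag{3.10}$$

*The bound on $\Delta$.* For $s\le1/2$ we have $h(s)\le s\ln(e/s)\le5\ell s+L^{-5}$. By symmetry, $h(s)\le10\ell s(1-s)+L^{-5}$ on $[0,1]$. With (3.3) this gives
$$E_{j+1}\le2\langle h(a)\rangle+2\langle h(b)\rangle\le20\ell\varphi_j+O(\ell).$$
Hence $j\delta+\varphi_j/2\ge Y_{j+1}-O(1)$.

If $Y_{j+1}\ge L+1000\ell$, then (3.10) gives $E_j-E_{j+1}\ge40\delta\ell$, that is, $Y_j\ge Y_{j+1}$. Iterating would contradict $Y_0=0$. So $Y_j<L+1000\ell$ for all $j$. This proves the bound on $\Delta$. Since $\Delta\ge L$, it also gives
$$\langle h(a^j)\rangle\le E_j\le40\ell\,(1000\ell+\Delta-j\delta).\tag{3.11}$$

*The last assertion.* Sum (3.10) over the $\Theta(\ell)$ indices with $2\ell\le\Delta-j\delta\le3\ell$. By (3.11), one of them has $\varphi_j=O(\ell)$. If $\langle I\setminus H(t)\rangle\le\ell$, then $t\ge u_{j+1}$ for this index. By concavity of $s(1-s)$,
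$$\langle p(t)(1-p(t))\rangle\le\varphi_j+\langle I\setminus H_j\rangle=O(\ell).$$

*The time $t_0$.* Take $t_0=u_j$ with $\Delta-j\delta=\ell^2+O(1)$. From now on write $a=p_01_H$ and $y=p_01_{H^c}$. By (3.11), $\langle h(a)\rangle=O(\ell^3)$. Since $\Phi(a,y)\ge0$,
$$\Pi(a,y)\le\langle h(y)\rangle+O(\ell^3).$$

Define $x$ by $1-x=\max\{1-a,1/L\}^{1-1/\ell}$. Then $x\le a$ and $\Pi(x,y)\le(1-1/\ell)\Pi(a,y)$. Also $1-x\le e\max\{1-a,1/L\}$. Use this bound where $a\ge1/2$, and $x\ge0$ elsewhere, to get
$$\langle x\rangle\ge\langle a\rangle-O(\langle h(a)\rangle+1)\ge L-O(\ell^3).$$
Lemma 7 now gives $(1-1/\ell)\Pi(a,y)\ge\langle h(y)\rangle-O(\ell^5)$. Comparing the two bounds on $\Pi(a,y)$ shows that $\langle h(y)\rangle=O(\ell^6)$. ∎

### 3.5 Proof of Proposition 10

The formula for $\langle b\rangle$ holds because $K\theta_{i+1}=O(\ell^{-2})$.

Resample the labels that are unrevealed at time $t_1$, independently $K$ times. This gives local independent sets $I^1,\dots,I^K$ that are independent copies of $I$ given $\mathcal F_{t_1}$. Define two processes.

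- Let $\sigma_v\in\{0,1\}^K$ have $j$th entry $1$ if and only if $p_v>\theta_i$ and $v\in I^j$.
- Let $\tau_v=j$ if $v\in D$ and $I^j$ is the only copy containing $v$. If there is no such $j$, let $\tau_v=0$.

Given $\mathcal F_{t_0}$, each entry of $\sigma_v$ has mean $x_v$, and each nonzero value of $\tau_v$ has probability $b_v$. If $\tau_{o'}=j$, then the $j$th entry of $\sigma_o$ vanishes. Consequently
$$d^2I(\sigma_o;\tau_{o'}|\mathcal F_{t_0})\ge K\,\Pi(x,b),\qquad d\,H(\tau_o|\mathcal F_{t_0})\le K\langle h(b)+b\rangle.\tag{3.12}$$

To bound the entropy of $\sigma_o$, call $o$ *low* if $p_o\le\theta_i$, *solid* if $p_o\ge1-\theta_i$, and *intermediate* otherwise. We first describe the class of $o$, and then $\sigma_o$ given the class. A low vertex has $\sigma_o=0$.

*The class.* Given $\mathcal F_{t_0}$, Markov's inequality shows that $o$ is not low with probability at most $p_0/\theta_i$, and not solid with probability at most $(1-p_0)/\theta_i$. So the class has conditional entropy $O(h(p_0)/\theta_i)$. By Proposition 9, its contribution to $d\,H(\sigma_o|\mathcal F_{t_0})$ is $O(\ell^6/\theta_i)=o(K)$.

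*Solid vertices.* They have mass at most $4L$. By subadditivity of entropy over the $K$ entries, they contribute at most
$$K\rho_i\ln(4eL/\rho_i)\le K(\rho_i\ell+4).$$

*Intermediate vertices.* By (3.4) they have mass $O(\ell/\theta_i)$. Describe first the number $w$ of ones in $\sigma_o$, and then their positions. Given $p_o$, we have $\mathbb E\ln\binom Kw\le K\,\mathbb Eh(w/K)\le Kh(p_o)$. On this class, $h(p)=O(p(1-p)\ln\ell)$. So by (3.4) the contribution is
$$O(\ell\ln(K+1)/\theta_i)+O(K\ell\ln\ell)=O(K\ell\ln\ell).$$

Insert these bounds and (3.12) into part 2 of Lemma 6, and divide by $K$. Since $\langle b\rangle=O(\ell)$ by (3.4), the claim follows. ∎

### 3.6 Proof of Proposition 11

Let $w=\mathbb E_0[p\,1\{p\le\theta_2\}]$. By (3.4), $\langle w\rangle=O(\ell)$. Markov's inequality for $1-p$ gives
$$w\le\min\{p_0,\ \theta_2,\ 2\theta_2(1-p_0)\}.\tag{3.13}$$

**Lemma 12.** *Let $z\le w$ be a field, and let $y=\mathbb E_0[1_{I'}]$ for a local set $I'\subset I\setminus H$. Then $Q(z,y)\ge\frac12\langle z\rangle\langle y\rangle-o(1)$.*

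*Proof.* Let $a=p_01_H$ and $K=1/(2\theta_2)$. Define $x$ by $1-x=(1-a)(1-Kz)$. Since $Kz\le1/2$ and $\Phi(a,y)\ge0$,
$$\Pi(x,y)\le\Pi(a,y)+2KQ(z,y)\le\langle h(y)\rangle+O(\ell^3)+2KQ(z,y).$$
By (3.13), $\langle az\rangle\le2\theta_2\langle a(1-a)\rangle=O(\theta_2\ell^3)$. Hence
$$\langle x\rangle=\langle a\rangle+K\langle(1-a)z\rangle\ge L+K\langle z\rangle-O(\ell^3).$$
Also $\langle x\rangle\le3L$, $y\le L^{-4}$ and $\langle y\rangle=O(\ell^2)$. So Lemma 7 gives
$$2KQ(z,y)\ge K\langle z\rangle\langle y\rangle-O(\ell^5).$$
Divide by $2K=\ell^{20}$. ∎

*The first bound.* Apply Proposition 10 with $i=1$ and $D=H\cap\{p\le\theta_2\}$, and put $\mu=\langle b\rangle$. By (3.1) and (3.3), $\langle h(b)\rangle=O(\mu\ell+1)$. By (3.4), $\rho_1=O(\ell)$, and the field $y=x1_{H^c}$ has mass $\ell^2-O(\ell)$. Lemma 12 gives
$$\Pi(x,b)\ge Q(b,y)\ge\mu\ell^2/3-o(1).$$
Proposition 10 thus implies $\mu(\ell^2/3-O(\ell))=O(\ell^2)$. So $\mu=O(1)$, which proves the first bound.

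*The second bound.* Let $z=p\,1\{\theta_3<p\le\theta_2\}$, and now put $\mu=\langle z\rangle$ and $\bar z=\mathbb E_0z$. Since $\Phi(z)\ge0$,
$$Q(z,z)\le2\langle h(z)\rangle=O(\mu\ln\ell).$$
By the first bound, $\bar z1_{H^c}$ has mass $\mu-O(1)$. Lemma 12 therefore gives
$$Q(\bar z,\bar z)\ge\tfrac12\mu(\mu-O(1))-o(1).$$

To compare these two quantities, let $K=1/(4\theta_2)$. Then $Kz\le1/4$, so $[Kz,Kz]\le2K^2Q(z,z)$. By (3.13) and concavity, $h(K\bar z)\le Kh(\bar z)\le Kh(p_0)$. Lemma 6 and Proposition 9 yield
$$-K^2Q(z,z)\le\Phi(Kz)\le\Phi(K\bar z)\le O(K\ell^6)-\tfrac12K^2Q(\bar z,\bar z).$$
Hence $Q(\bar z,\bar z)\le2Q(z,z)+o(1)$. It follows that $\mu=O(\ln\ell)$. ∎

## 4 Proof of Theorem 1 and Corollary 3

A graph of maximum degree at most $D$ can be *padded* to a $D$-regular graph by attaching virtual trees, which the real vertices simulate. If the girth is large, then the algorithm of Proposition 8 selects each real vertex with the same probability as on $\mathbb T_D$. This proves Corollary 3.

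### 4.1 The Coloring Algorithm

Let $d=k(\ln k+2\ln\ln k-C)$. The argument below applies unchanged to random graphs of smaller average degree. We use the following result of Backhausz, Szegedy and Virág [5]: for a factor of i.i.d. on $\mathbb T_D$ with finite variance, the values at two vertices at distance two have correlation at most $3/(D-1)$ in absolute value.

We first describe a local rule on forests. Set aside all vertices of degree greater than $D_0=\lceil d+d^{2/3}\rceil$. Stage $j$ starts with a forest of maximum degree at most $D=D_j$. Put
$$\beta=\frac{\ln D+\ln\ln D-4}D,\qquad q_j=\lceil D/L^2\rceil,\qquad D_{j+1}=\lceil(1-\beta)^{q_j}D+D^{2/3}\rceil.$$
Pad the forest and generate $q_j$ independent local independent sets of density exactly $\beta$, using Proposition 8 and thinning. Each set gets a new color, and a vertex takes the color of the first set that contains it. Then set aside every uncolored vertex with more than $D_{j+1}$ uncolored neighbors in the current forest. Stop once $D_j\le d/L^2$.

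*The number of colors.* In every stage $q_j\beta=\Theta(1/L)$ and $\ln\ln D_j=\ell+o(1)$. Therefore
$$D_j-D_{j+1}\ge q_j(\ln D_j+\ell-O(1)).$$
So there are $O(L\ell)$ stages, and
$$\sum_jq_j\le\int_{d/(2L^2)}^{D_0}\frac{du}{\ln u+\ell-O(1)}\le\frac d{L+\ell}+O(d/L^2).$$

*The leftover vertices.* Condition on the earlier stages. The number of neighbors of a vertex that stay uncolored in stage $j$ has mean at most $(1-\beta)^{q_j}D_j$. By [5], its variance is at most $D_j$. So by Chebyshev's inequality the vertex is set aside in this stage with probability at most $D_j^{-1/3}$. The probability that a vertex is neither colored nor set aside in any stage is at most $\prod_jD_{j+1}/D_j\le L^{-2}$.

Apply the rule to $G(n,d/n)$, setting aside the $o(n)$ vertices that see a cycle within the radius of the rule plus one. Let $W$ be the set of all uncolored vertices. Then $\mathbb E|W|\le1.5\,n/L^2$ for large $d$ and $n$. Since the rule has bounded radius, the usual second moment estimate for neighborhood counts shows that $|W|\le2n/L^2$ with high probability.

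*Completing the coloring.* Let $\kappa=\lceil20d/L^2\rceil$. The probability that some set of $s\le2n/L^2$ vertices spans at least $\kappa s$ edges is at most
$$\sum_s\Big(\frac{en}s\Big)^s\Big(\frac{esd}{2\kappa n}\Big)^{\kappa s}\le\sum_s\Big(\frac{sL^2}{4n}\Big)^s=o(1).$$
So with high probability we can split $W$ into layers by repeatedly removing all vertices of degree less than $4\kappa$. Each step removes at least half of what remains. Color the layers greedily, from the last to the first, with $4\kappa$ new colors.

In total we use at most $d/(L+\ell-C_1)$ colors, for an absolute constant $C_1$. Since $L+\ell\ge\ln k+2\ln\ln k$, this is at most $k$ when $C\ge C_1$. The local rule acts on a graph of bounded degree and the completion takes linear time, so the running time is $O(n)$.

For the local version, keep only the first $\lceil\log_2(2/\eta)\rceil$ layers. Color each layer in random order, and truncate the radius as in Remark 4. This proves part 1.

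### 4.2 The Limit for Local Algorithms

The neighborhoods in $G(n,d/n)$ converge to the Galton–Watson tree with $\mathrm{Po}(d)$ offspring. Fix a local algorithm and a color, and let $\alpha$ be the probability that the root of this tree receives that color. We simulate the algorithm on $\mathbb T_D$, where $D=\lfloor d-d^{2/3}\rfloor$.

Each vertex $v$ of $\mathbb T_D$ draws an independent $N_v\sim\mathrm{Po}(d)$, and is *good* if $N_v\ge D-1$. Each good vertex $v$ modifies its neighborhood as follows.

- It keeps its edges to good neighbors.
- It replaces each bad neighbor by a virtual Galton–Watson tree, conditioned on the root having fewer than $D-1$ children.
- It attaches $N_v-D+1$ further virtual Galton–Watson trees.

All virtual trees are independent. Run the algorithm on the resulting forest. The good vertices that receive the fixed color form a local independent set of $\mathbb T_D$.

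Seen from a good vertex $o$, all other vertices have independent $\mathrm{Po}(d)$ numbers of children, and $o$ itself has $N_o+1$ children. For $j\ge D$,
$$\mathbb P(N_o+1=j)=\frac jd\,\mathbb P(\mathrm{Po}(d)=j)\ge\frac Dd\,\mathbb P(\mathrm{Po}(d)=j).$$
Hence $\alpha_D\ge\frac Dd\big(\alpha-\mathbb P(\mathrm{Po}(d)<D)\big)$, and Theorem 2 gives
$$\alpha\le\frac{L+\ell+O(\sqrt{\ell\ln\ell})}d.$$
This bound, with an explicit constant in the error term, decreases in $d$. At the degree stated in part 2 we have $L+\ell=\ln k+2\ln\ln k+o(1)$. So for $C$ large, $k\alpha\le1-1/\ln k$ at this degree and at all larger ones. Summing over the colors proves part 2. ∎

## 5 Conclusion

We have determined the first two terms of the threshold for local message passing, both for coloring and for independent sets. For coloring, the threshold lies beyond the clustering and freezing transitions of the uniform distribution. Three questions remain.

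1. The two bounds in Theorem 2 differ by $o(\ln\ln d)$. Is $d\alpha_d=\ln d+\ln\ln d+O(1)$?
2. Our impossibility result needs a bounded radius. It does not cover algorithms whose number of rounds grows with $n$, such as the version of BP in [11]. Does the same threshold hold for them, or for low degree polynomials?
3. All our results are for large $k$. Can exchange steps improve the known algorithms for 3-coloring, where the gap to the colorability threshold is still open [10, 13]?
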